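\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bone}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cF}{\mathcal{F}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{alg}{Algorithm}

\title{Tight Approximations for Vector Bin Packing\\ at Every Precision}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In \textsc{$d$-Dimensional Vector Bin Packing} ($d$VBP), $n$ vectors from $[0,1]^d$ must be placed in as few unit-capacity bins as possible. For large fixed $d$, the best asymptotic approximation ratios have had the form $\ln d+O(1)$ for over twenty years. The best lower bound, due to Sandeep (FOCS 2021), is $\Omega(\log d)$.

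We show that for polynomially bounded numbers the approximation threshold is $\frac12\ln d$. If every nonzero entry is at least $1/W$, our algorithm uses at most $(\frac12\ln d+1.55)\OPT+O(\log^{d-1}W)$ bins in expectation. Its exact ratio improves on the earlier ones for every $d\ge3$; for $d=3$ the ratio drops from $2$ to $1.694$. Conversely, a ratio of $\frac12\ln d-O(\ln\ln d)$ is NP-hard to achieve, even if all entries are multiples of $1/n$.

We also determine the whole trade-off between the ratio, the precision and the bin capacity. For every integral capacity and every additive term $\log^bW$ or $W^a$, we give an explicit $\beta$ such that the best possible ratio lies between $\ln\beta-O(\ln\ln\beta)$ and $\ln\beta+5$. All of these upper bounds are attained by one algorithm: the iterative randomized rounding of Kulik, Mnich and Shachnai (FOCS 2023), with the small items packed separately.
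\end{abstract}

\section{Introduction}

When jobs consume several resources at once, hosting them on as few identical machines as possible is a bin packing problem over vectors. An instance of \textsc{$d$-Dimensional Vector Bin Packing} ($d$VBP) consists of a set $I$ of $n$ items and a rational volume function $v:I\to[0,1]^d$. A \emph{configuration} is a set $C\subseteq I$ whose volume $v(C)=\sum_{i\in C}v(i)$ is at most $1$ in every coordinate. A \emph{solution} is a family of configurations, or bins, that covers $I$. We write $\OPT$ for the least size of a solution, and we treat $d$ as a constant.

Algorithms for $d$VBP are compared by their \emph{asymptotic ratio}, which is $\alpha$ if they use $\alpha\cdot\OPT$ bins plus a lower-order additive term. Chekuri and Khanna~\cite{CK04} obtained the ratio $\ln d+O(1)$. Bansal, Caprara and Sviridenko~\cite{BCS10} reduced it to $1+\ln d+\eps$. Kulik, Mnich and Shachnai~\cite{KMS23} lowered it by a further amount $\chi(d)>0$, which tends to zero as $d$ grows. They did so by iterative randomized rounding, and remarked that their analysis of this method for general $d$ could probably be improved considerably. On the other side, Sandeep~\cite{San21} proved that a ratio of $c\ln d$ is NP-hard for some constant $c>0$. These results leave the coefficient of $\ln d$ undetermined.

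We determine this coefficient, and find that it depends on the size of the numbers in the input. Let $W\ge2$ be an integer. An instance has \emph{precision $W$} if all entries of all volumes are multiples of $1/W$. It has \emph{range $W$} if every nonzero entry is at least $1/W$; this is a weaker condition.

\subsection{Our Contribution}

Let $\beta_d$ be the largest integer with $\binom{\beta_d}{2}\le d-1$. Our main algorithmic result halves the leading term of the known ratios.

\begin{thm}\label{thm:alg}
For every $d\ge1$ and $\eps>0$ there is a randomized polynomial-time algorithm for $d$VBP which, on every instance of range $W$, returns a solution of expected size at most
\[
(1+\ln\beta_d+\eps)\cdot\OPT+O(\log^{d-1}W).
\]
Moreover, $1+\ln\beta_d<\frac12\ln d+1.55$.
\end{thm}

If the numbers are polynomially or quasi-polynomially bounded, the additive term is polylogarithmic in $n$. Table~\ref{tab} compares the ratio with earlier work. The coefficient $\frac12$ cannot be improved.

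\begin{thm}\label{thm:hard}
There is a constant $c$ such that, for every sufficiently large $d$, no polynomial-time algorithm packs all $d$VBP instances of precision $n$ into $(\frac12\ln d-c\ln\ln d)\cdot\OPT+o(n)$ bins, unless $\mathsf P=\mathsf{NP}$.
\end{thm}

\begin{table}[t]
\centering
\begin{tabular}{lcccccc}
\toprule
Reference & $d=3$ & $d=4$ & $d=10$ & $d=100$ & arbitrary $d$ & additive term\\
\midrule
\cite{BCS10} & 2.10 & 2.39 & 3.31 & 5.61 & $1+\ln d$ & $o(\OPT)$\\
\cite{BEK16} & 2 & 2.5 & 5.5 & 50.5 & $(d+1)/2$ & $o(\OPT)$\\
\cite{KMS23} & 2.10 & 2.39 & 3.31 & 5.61 & $1+\ln d-\chi(d)$ & $o(\OPT)$\\
\textbf{This paper} & 1.70 & 2.10 & 2.39 & 3.64 & $\frac12\ln d+1.55$ & $O(\log^{d-1}W)$\\
\bottomrule
\end{tabular}
\caption{Asymptotic ratios for $d$VBP, rounded up and with $\eps$ omitted.}\label{tab}
\end{table}

The two theorems describe one point on a trade-off, which we determine in full. We allow the bins to have \emph{capacity} $B\in\mathbb N$, meaning that $C$ is a configuration if $v(C)\le B\cdot\bone$. This is $d$VBP restricted to items that occupy at most a $1/B$ fraction of a bin in each coordinate. The case $B=1$ is the general problem.

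\begin{thm}\label{thm:tradeoff}
Let $d,B\ge1$ be integers, and let $\Phi$ and $\beta$ be given by one of the following two lines:
\begin{align*}
\Phi(W)&=\log^bW, & \beta&=\max\Big\{\Big(\frac{d}{b+1}\Big)^{1/B},\ d^{1/(B+1)}\Big\}, && b\in\{0,1,2,\dots\};\\
\Phi(W)&=W^a, & \beta&=\Big(\frac da\Big)^{1/(B+1)}, && a\in\{1,\dots,d\}.
\end{align*}
Consider $d$VBP with capacity $B$, and let $W$ denote the precision of the instance.
\begin{enumerate}
\item A randomized polynomial-time algorithm, which does not depend on $\Phi$, returns a solution of expected size at most $(\ln\beta+5)\cdot\OPT+O(\Phi(W))$.
\item If $\beta$ exceeds a constant that depends only on $B$, then no polynomial-time algorithm always returns a solution of size at most $(\ln\beta-c\ln\ln\beta)\cdot\OPT+O(\Phi(W))+o(n)$, unless $\mathsf P=\mathsf{NP}$. Here $c$ is an absolute constant.
\end{enumerate}
\end{thm}

Both hardness statements hold for randomized algorithms unless $\mathsf{RP}=\mathsf{NP}$. We point out two consequences of Theorem~\ref{thm:tradeoff}.

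First, the dependence on $W$ in Theorem~\ref{thm:alg} is necessary. For $B=1$ and $b=0$ the threshold is $(1\pm o(1))\ln d$. It reaches $(\frac12+o(1))\ln d$ only when $b\ge d^{1/2-o(1)}$. Thus $d$VBP has different approximation thresholds for polynomially and for exponentially large numbers.

Second, the case $b=0$ places no restriction on the numbers and has a constant additive term. It shows that the threshold for items of size at most $1/B$ is $(\frac1B\pm o(1))\ln d$. In particular, the coefficient is already halved if no item exceeds half a bin.

\subsection{Related Work}

Fernandez de la Vega and Lueker~\cite{FL81} introduced linear grouping and obtained the ratio $d+\eps$, which is an approximation scheme for $d=1$. No such scheme exists for $d=2$ unless $\mathsf P=\mathsf{NP}$~\cite{Woe97,Ray21}. The \emph{Round\&Approx} framework~\cite{BCS10} converts a suitable $\beta$-approximation into a $(1+\ln\beta+\eps)$-approximation, and was applied with $\beta=d+\eps$. Bansal, Eli\'a\v{s} and Khan~\cite{BEK16} obtained the ratio $\frac{d+1}2+\eps$. They also announced the ratio $\ln d+0.807+o(1)$, but an error in its proof is reported in~\cite{KMS23}. For $d=2$, Kulik et al.~\cite{KMS23} obtained $\frac43+\eps$.

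The closest precursor of our algorithm concerns $d$-dimensional \textsc{Knapsack}. Doron-Arad, Kulik and Manurangsi~\cite{DKM24} round both the costs and their complements geometrically. They show that this loses a factor $O(\sqrt d)$ in profit while leaving polylogarithmically many types. Our structural lemma develops this idea. The exponents $1/B$ and $1/(B+1)$ are familiar from packing integer programs~\cite{Sri99,CK04}, and similar ones govern online vector packing~\cite{ACKS13}.

The closest precursor of our lower bound is Sandeep's reduction~\cite{San21}. It starts from set cover instances in which sets have size $k$ and meet in at most one element. These are hard to approximate within $\Omega(\log k)$~\cite{KAR00}, and he represents them in $k^{O(1)}$ dimensions. Both steps lose a constant factor. We follow the same plan and make both steps tight. For the first we adapt the partition systems of Feige~\cite{Fei98}, which Trevisan~\cite{Tre01} used for sets of bounded size. For the second we use, as Sandeep does, a decomposition into simple subgraphs in the spirit of~\cite{CFS08}. We also use the standard test of equality by two complementary coordinates (see, e.g.,~\cite{DKM24}).

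\subsection{The Algorithm}

An instance is \emph{$K$-bounded}, for an integer $K\ge2$, if every configuration has at most $K$ items. For $S\subseteq I$, the configuration LP is
\[
\LP(S):\qquad \min\sum_Cx_C\quad\text{subject to}\quad\sum_{C\ni i}x_C=1\ \ (i\in S),\qquad x\ge0,
\]
where $C$ ranges over the configurations contained in $S$. For a $K$-bounded instance and constant $K$, this program has polynomial size and can be solved exactly. The following is the algorithm of Kulik et al.~\cite{KMS23}, specialized to such instances.

\begin{alg}[Iterative Randomized Rounding]\label{alg:irr}
The input is a $K$-bounded instance and a parameter $\delta\in(0,\frac12]$. Let $S_0=I$ and $J=\lceil\delta^{-1}\ln(K/\delta)\rceil$.
\begin{enumerate}
\item For $j=1,\dots,J$:
\begin{enumerate}
\item Compute an optimal solution $x$ of $\LP(S_{j-1})$, and let $z_j$ be its value.
\item Sample $\lceil\delta z_j\rceil$ configurations independently, choosing $C$ with probability $x_C/z_j$.
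\item Let $S_j$ consist of the items of $S_{j-1}$ that lie in no sampled configuration.
\end{enumerate}
\item Return all sampled configurations and one additional bin for each item of $S_J$.
\end{enumerate}
\end{alg}

We analyze it by comparison with a solution in which many items are interchangeable.

\begin{defn}[Template]
A \emph{pattern} is a sequence of at most $K$ vectors in $\mathbb R^d_{\ge0}$, called \emph{slots}, whose sum is at most $B\cdot\bone$. A set of items \emph{fits} a pattern if its items can be assigned to distinct slots so that the volume of each item is at most its slot in every coordinate. A \emph{$(\beta,P)$-template} is a list of at most $P$ patterns and a partition of $I$ into at most $\beta\cdot\OPT+P$ sets, each of which fits a pattern from the list.
\end{defn}

\begin{lemma}\label{lem:round}
If a $K$-bounded instance has a $(\beta,P)$-template with $\beta,P\ge1$, then Algorithm~\ref{alg:irr} returns a solution of expected size at most $(1+\ln\beta+3\delta)\cdot\OPT+O(P)$. The hidden constant depends only on $K$ and $\delta$.
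\end{lemma}

This is the Round\&Approx bound~\cite{BCS10,KMS23}, with the dependence on the number of patterns made explicit. The algorithm never computes the template. Hence a single run benefits from every template the instance has.

\subsection{Technical Contribution}

Consider one coordinate of a unit bin with a bounded number of items. If the largest item is removed, the rest leave a constant amount of free space and can be rounded to constantly many values. Suppose instead that the largest item stays, with volume $1-r$, and the second largest is removed. The free space is now a constant fraction of $r$, so rounding requires only the order of magnitude of $r$. There are $O(\log W)$ orders of magnitude. With a constant number of patterns we must therefore isolate $d$ \emph{items} in each bin. With polylogarithmically many patterns it suffices to separate $d$ \emph{pairs}, and a graph with $d$ edges can be colored with $O(\sqrt d)$ colors.

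Small items are a known obstacle to arguments of this kind; see the discussion in~\cite{KMS23}. We glue together small items of nearly the same direction before sampling. After this step, concentration is needed only for numbers of items.

The lower bound has the same two regimes. We construct set cover instances with sets of size $k$ that are hard to approximate within $(1-o(1))\ln k$. In these instances, every large collection of elements that pairwise share a set lies in a single set. It then suffices to enforce constraints on pairs. With polynomial precision, one coordinate compares two items, and $k^{2+o(1)}$ coordinates suffice. With exponential precision, one coordinate compares an item with the entire rest of the bin, and $k^{1+o(1)}$ coordinates suffice.

\subsection{Organization}

Section~\ref{sec:prelim} collects notation and tools. Section~\ref{sec:alg} proves Lemma~\ref{lem:round} and Theorem~\ref{thm:alg}. Section~\ref{sec:upper} proves the first part of Theorem~\ref{thm:tradeoff}, and Section~\ref{sec:hard} proves its second part and Theorem~\ref{thm:hard}. Three probabilistic lemmas are deferred to Section~\ref{sec:prob}. Section~\ref{sec:disc} lists the questions that remain.

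\section{Preliminaries}\label{sec:prelim}

We write $[k]=\{1,\dots,k\}$ and $x^+=\max\{x,0\}$, and $\log$ is to base $2$. For $S\subseteq I$, $\OPT(S)$ is the optimum of the instance restricted to $S$. Items of volume zero can be added to any bin, so we ignore them. The constants in $O(\cdot)$ may depend on fixed parameters such as $d$, $B$, $K$ and $\delta$, but not on the instance or on $W$. We choose $\delta$ so that $1/(2\delta)$ is an integer.

\subsection{The Residual Instance}

The next lemma says that Algorithm~\ref{alg:irr} reduces all classes of a fixed partition at least at the expected rate, up to a small total error. Its proof is in Section~\ref{sec:prob}.

\begin{lemma}\label{lem:decay}
In Algorithm~\ref{alg:irr}, $\Pr(i\in S_j)\le e^{-\delta j}$ for all $i\in I$ and $0\le j\le J$. Furthermore, for every fixed partition $\cA$ of $I$, the quantity $\Delta_j=\sum_{A\in\cA}\big(|S_j\cap A|-e^{-\delta j}|A|\big)^+$ satisfies
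\[
\E[\Delta_j]\le jK\sqrt{2|\cA|\cdot\OPT}.
\]
\end{lemma}

\subsection{Small Items}

The \emph{weight} of an item is $w(i)=\sum_{t=1}^dv_t(i)$. An item is \emph{small} if $w(i)<\delta$ and \emph{large} otherwise. An instance with only large items is $K$-bounded for $K=dB/\delta$. We use the following standard fact.

\begin{lemma}\label{lem:vertex}
Let $X$ be a set of items whose entries are all at most $2\delta$. Suppose that $X$ can be assigned fractionally to $m$ bins with given capacity vectors. Then in polynomial time we can pack $X$ integrally into these bins and at most $2\delta dm+1$ additional unit bins.
\end{lemma}
\begin{proof}
Apart from nonnegativity, the fractional assignments are described by $|X|$ equations and $dm$ inequalities. A vertex of this polytope has at most $|X|+dm$ nonzero entries, so it splits at most $dm$ items. Keep the other items in place, and pack the split items $1/(2\delta)$ to a bin.
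\end{proof}

\subsection{Label Cover}

A \textsc{Label Cover} instance consists of a biregular bipartite graph $(X,Y,E)$, alphabets $\Sigma$ and $\Gamma$, and a map $\pi_{xy}:\Sigma\to\Gamma$ for every edge. A labeling assigns $\sigma_x\in\Sigma$ to each $x\in X$ and $\gamma_y\in\Gamma$ to each $y\in Y$. It satisfies the edge $xy$ if $\pi_{xy}(\sigma_x)=\gamma_y$. The \emph{value} of the instance is the largest fraction of edges satisfied by a labeling. The following consequence of the PCP theorem and parallel repetition is the only hardness result we use.

\begin{thm}[\cite{ALMSS98,Raz98,Fei98}; see also {\cite[Section 2]{San21}}]\label{thm:lc}
There is an integer $c_0\ge1$ such that, for every $\eta\in(0,\frac12]$, it is NP-hard to distinguish instances of value $1$ from instances of value at most $\eta$, even if both degrees and both alphabet sizes are at most $\eta^{-c_0}$.
\end{thm}

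\section{An Asymptotic $(\frac12\ln d+O(1))$-Approximation}\label{sec:alg}

Theorem~\ref{thm:alg} follows from Lemma~\ref{lem:round} and two further lemmas, both for $B=1$. The first eliminates the small items.

\begin{lemma}[Gluing]\label{lem:glue}
Given an instance of range $W$, we can in polynomial time pack some small items into $O(\log^{d-1}W)$ bins and merge the other small items into groups, with the following property. The instance whose items are the groups and the original large items has range $W$, has only large items, and has optimum at most $(1+4d\delta)\cdot\OPT+O(1)$.
\end{lemma}

\begin{lemma}\label{lem:template}
Every $K$-bounded instance of range $W$ has a $\big((1+\delta)\beta_d,\ O(\log^{d-1}W)\big)$-template.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
Apply Lemma~\ref{lem:glue} and run Algorithm~\ref{alg:irr} on the resulting instance, with $K=d/\delta$. By Lemmas~\ref{lem:round} and~\ref{lem:template}, the expected number of bins is at most
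\[
(1+\ln\beta_d+4\delta)(1+4d\delta)\cdot\OPT+O(\log^{d-1}W).
\]
For small enough $\delta$ this is the stated bound. Since $\beta_d-1\le\binom{\beta_d}2\le d-1$, we have $\beta_d^2\le2(d-1)+\beta_d\le3d$. Finally, $1+\frac12\ln3<1.55$.
\end{proof}

The rest of this section proves the three lemmas. Sections~\ref{sec:round} and~\ref{sec:struct} apply to every capacity $B$.

\subsection{Proof of Lemma~\ref{lem:round}}\label{sec:round}

Fix a pattern for each set of the template and a slot for each item. Let $m_\pi$ be the number of sets with pattern $\pi$, and let $A_{\pi,\ell}$ be the set of items placed in the $\ell$-th slot of $\pi$. These classes form a partition $\cA$ of $I$ with $|\cA|\le KP$ and $|A_{\pi,\ell}|\le m_\pi$. Choosing at most one item from each class of $\pi$ always yields a configuration. Therefore
\[
\OPT(S_j)\le\sum_\pi\max_\ell|S_j\cap A_{\pi,\ell}|\le e^{-\delta j}\sum_\pi m_\pi+\Delta_j\le\beta e^{-\delta j}\OPT+P+\Delta_j .
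\]
Also $\OPT(S_j)\le\OPT$. By Lemma~\ref{lem:decay},
\[
\E[\OPT(S_j)]\le\min\{1,\beta e^{-\delta j}\}\cdot\OPT+P+JK\sqrt{2KP\cdot\OPT}.
\]
Iteration $j+1$ samples at most $\delta\,\OPT(S_j)+1$ configurations, and
\[
\delta\sum_{j\ge0}\min\{1,\beta e^{-\delta j}\}\le\delta+\int_0^\infty\min\{1,\beta e^{-x}\}\,dx=\delta+1+\ln\beta .
\]
The remaining terms sum to at most $J+JP+J^2K\sqrt{2KP\cdot\OPT}$. By the AM--GM inequality, this is at most $\delta\,\OPT+O(P)$. The last step of the algorithm opens $\E|S_J|\le(\delta/K)n\le\delta\,\OPT$ bins in expectation. Adding the three contributions proves the lemma. \qed

\subsection{The Structural Property}\label{sec:struct}

Let $C$ be a configuration of a $K$-bounded instance. The \emph{$t$-order} of $C$ lists its items by non-increasing $v_t$, with ties broken in a fixed way. The \emph{depth} of a subset $Q\subseteq C$ in coordinate $t$ is the largest $h$ such that the first $h$ items in the $t$-order all belong to $Q$.

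Enumerate $Q=\{i_1,\dots,i_q\}$ once, independently of $t$. A \emph{$t$-profile} of $Q$ is a vector $u\in\mathbb R^K_{\ge0}$ such that $\sum_\ell u_\ell\le B$ and $u_\ell\ge v_t(i_\ell)$ for all $\ell\le q$. Given a $t$-profile for each $t\in[d]$, write these profiles as the rows of a $d\times K$ matrix. Its columns form a pattern that $Q$ fits.

\begin{lemma}[Structural Property]\label{lem:struct}
For $0\le h\le K$ there is a set $\cU_h\subseteq\mathbb R^K_{\ge0}$, depending only on $K$, $B$ and $W$, with
\[
|\cU_h|=\begin{cases}O(1)&h<B,\\ O(\log W)&h=B,\\ O(W^h)&h>B,\end{cases}
\]
such that the following holds. Let $Q\subseteq C$ have depth $h$ in coordinate $t$. If $h\le B$ and the instance has range $W$, or if $h>B$ and the instance has precision $W$, then $Q$ has a $t$-profile in $\cU_h$.
\end{lemma}

\begin{proof}
Let $H$ consist of the first $h$ items in the $t$-order, let $R=Q\setminus H$, and let $r=B-v_t(H)$. We construct a profile and count the vectors that the construction can produce. Unused entries are $0$. There are $O(1)$ choices for the positions of $H$ and $R$ among the $K$ entries, so we regard these positions as fixed.

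\emph{Case 1: $r<1/W$.} Then $h\ge B$, and all items of $R$ have volume $0$ in coordinate $t$. We give them the entry $0$. If $h=B$, we give each item of $H$ the entry $1$, which produces one vector. If $h>B$, we give each item of $H$ its exact volume, which produces at most $(W+1)^h$ vectors.

\emph{Case 2: $r\ge1/W$.} We first show that
\begin{equation}\label{eq:slack}
v_t(R)\le(1-1/K)\,r .
\end{equation}
This is clear if $R=\emptyset$. Otherwise, let $i^*$ be item number $h+1$ in the $t$-order. It is not in $Q$, and it is at least as large as each of the at most $K-1$ items of $R$. Hence $v_t(R)\le(K-1)v_t(i^*)$. Together with $v_t(R)+v_t(i^*)\le r$, this gives~\eqref{eq:slack}.

Let $\mu$ be the integral power of $2$ with $r/(2K^2)<\mu\le r/K^2$. Round $v_t(i)$ up to a multiple of $\mu$ for every $i\in Q$. The total increase is at most $K\mu\le r/K$, so by~\eqref{eq:slack} the result is a profile.

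The entries of $R$ are multiples of $\mu$ in $[0,(2K^2+1)\mu]$, so they have $O(1)$ possible values once $\mu$ is known. If $h\le B$, every item of $H$ has volume at least $1-r$. The entries of $H$ are then multiples of $\mu$ in $[1-2K^2\mu,\,1+\mu]$, and they too have $O(1)$ possible values once $\mu$ is known. Since $1/W\le r\le B$, there are $O(\log W)$ choices for $\mu$. If $h<B$, then $r\ge1$ and there are only $O(1)$ choices. Finally, if $h>B$, the volumes of the items of $H$ in coordinate $t$ have at most $(W+1)^h$ possibilities. They determine $r$, $\mu$ and the entries of $H$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:template}}

Take an optimal solution whose bins partition $I$. For each bin $C$, form a graph on $C$ as follows: for every $t\le d-1$, join the first two items in the $t$-order, if they exist. The graph has at most $d-1$ edges. In a proper coloring with the fewest colors, every two color classes are joined by an edge. Hence $\beta_d$ colors suffice. Each color class has depth at most $1$ in the coordinates $1,\dots,d-1$.

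We have thus partitioned $I$ into $M\le\beta_d\cdot\OPT$ configurations. By Lemma~\ref{lem:struct}, in the first $d-1$ coordinates each of them fits one of $P_1=O(\log^{d-1}W)$ \emph{partial patterns} with $K$ slots. We treat the last coordinate by linear grouping~\cite{FL81}.

Consider a partial pattern $\pi$ that is used by $m_\pi$ sets, and one of its slots. Sort the items in this slot by non-increasing $v_d$. Split them into consecutive groups $G_1,G_2,\dots$ of $\lceil\delta m_\pi/K\rceil$ items each, where the last group may be smaller. There are at most $K/\delta$ groups. In a set whose item in this slot belongs to $G_g$, let the last coordinate of the slot be $\min_{i\in G_g}v_d(i)$. In a set that does not use the slot, let it be $0$.

Doing this for all slots completes the partial pattern of each set to a pattern, because the new entries sum to at most the load of the set in coordinate $d$. Each partial pattern has at most $(K/\delta+1)^K$ completions.

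Now move the items of $G_{g+1}$ to distinct places previously held by items of $G_g$, for all $g\ge1$. Each moved item fits its new slot. Put each item of $G_1$ in a set of its own, which fits the pattern with the single slot $\bone$. The number of new sets is at most $\sum_\pi K(\delta m_\pi/K+1)\le\delta M+KP_1$. This gives the required template. \qed

\subsection{Proof of Lemma~\ref{lem:glue}}

We classify the small items by direction, as is done in vector scheduling~\cite{BOVZ16}. The \emph{direction} of a small item $i$ is the vector $\theta$ in which $\theta_t$ is the largest integral power of $1+\delta$ not exceeding $v_t(i)/w(i)$. If $v_t(i)=0$, we set $\theta_t=0$. Thus
\begin{equation}\label{eq:dir}
w(i)\,\theta\le v(i)\le(1+\delta)\,w(i)\,\theta .
\end{equation}
Every nonzero ratio $v_t(i)/w(i)$ lies in $[1/W,1]$, and at least one of them lies in $[1/d,1]$. So there are $O(\log^{d-1}W)$ directions.

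For each direction, greedily merge its items into groups of weight in $[\delta,2\delta)$. The items left over have total weight less than $\delta$, and we pack them into one bin. The new instance has range $W$ and only large items. It remains to bound its optimum.

Take an optimal solution of the original instance, with $m$ disjoint bins, and keep the large items in place. Let $w_{b,\theta}$ be the weight of the small items of direction $\theta$ in bin $b$, and let $w_\theta=\sum_bw_{b,\theta}$. Assign to bin $b$ a fraction $w_{b,\theta}/((1+\delta)w_\theta)$ of each group of direction $\theta$. By the upper bound in~\eqref{eq:dir}, these fractions have total volume at most $w_{b,\theta}\,\theta$. By the lower bound, this is at most the volume of the small items of direction $\theta$ that were in $b$. So no bin overflows.

A fraction $\delta/(1+\delta)$ of each group is still unassigned. These fractions have total volume at most $\delta m\cdot\bone$, and we spread them evenly over $\lceil\delta m\rceil$ new bins. By Lemma~\ref{lem:vertex}, the new instance has a solution of size at most
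\[
(1+2\delta d)(m+\lceil\delta m\rceil)+1\le(1+4d\delta)m+O(1). \tag*{\qed}
\]

\section{Upper Bounds at Every Precision}\label{sec:upper}

For the first part of Theorem~\ref{thm:tradeoff} we replace the graph coloring by a random coloring, and we allow each set to be deep in a few coordinates.

\begin{lemma}\label{lem:general}
Let $a,b\ge0$ be integers, and let $\beta\ge1$ satisfy $\beta^B\ge d/(b+1)$ and $\beta^{B+1}\ge d/(a+1)$. Every $K$-bounded instance of precision $W$ and capacity $B$ has an $\big(8\beta,\ O(W^a\log^bW)\big)$-template.
\end{lemma}

\begin{proof}
Call a subset of a configuration \emph{shallow} if it has depth at least $B$ in at most $b$ coordinates, and its depths that exceed $B$ sum to at most $a$. By Lemma~\ref{lem:struct}, there is a list of $O(W^a\log^bW)$ patterns such that every shallow set fits one of them. One more pattern accommodates all singletons. It therefore suffices to partition each bin $C$ of an optimal solution into at most $8\beta$ sets, each of which is shallow or a singleton.

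Color the items of $C$ independently and uniformly with $q=\lceil2\beta\rceil\le3\beta$ colors. Let $h_t$ be the depth in coordinate $t$ of the color class that contains the first item in the $t$-order. Then $\Pr(h_t\ge\ell)\le q^{1-\ell}$. Since $q\ge2$,
\[
\E\big[h_t\cdot\mathbf 1_{h_t>B}\big]=B\Pr(h_t>B)+\sum_{\ell>B}\Pr(h_t\ge\ell)\le(B+2)q^{-B}.
\]
For each $t$, place the \emph{charge}
\[
\frac{\mathbf 1_{h_t\ge B}}{b+1}+\frac{h_t\cdot\mathbf 1_{h_t>B}}{a+1}
\]
on the first item in the $t$-order. The expected total charge is at most
\[
\beta^Bq^{1-B}+(B+2)\beta^{B+1}q^{-B}\le\big(2^{1-B}+(B+2)2^{-B}\big)\beta\le\tfrac52\beta .
\]
Fix a coloring whose total charge is at most $\frac52\beta$.

Split each color class into singletons, and repeatedly merge two parts of the same class whose combined charge is less than $1$. At the end, any two parts of a class have combined charge at least $1$. A class of charge $\omega$ therefore has at most $1+2\omega$ parts, and $C$ has at most $q+5\beta\le8\beta$ parts.

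A part $Q$ that is not a singleton has charge less than $1$. If $Q$ has positive depth in coordinate $t$, then $Q$ carries the charge of $t$, and its depth is at most $h_t$. Hence $Q$ is shallow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tradeoff}, part 1]
Let $\delta=1/(10d)$ and let $X$ be the set of small items. Spreading $X$ evenly over $\lceil\max_tv_t(X)/B\rceil\le\OPT$ bins is a feasible fractional assignment. By Lemma~\ref{lem:vertex} we can pack $X$ into at most $(1+2d\delta)\OPT+1$ bins. We run Algorithm~\ref{alg:irr} on the large items.

If $\Phi(W)=\log^bW$, apply Lemma~\ref{lem:general} with the parameters $(0,b)$. If $\Phi(W)=W^a$, apply it with the parameters $(a-1,d)$, and note that $W^{a-1}\log^dW=O(W^a)$. In both cases the large items have an $(8\beta,O(\Phi(W)))$-template. By Lemma~\ref{lem:round}, the total expected size is at most $(2+\ln8+\ln\beta+2d\delta+3\delta)\OPT+O(\Phi(W))$. The coefficient of $\OPT$ is less than $\ln\beta+5$.
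\end{proof}

\section{Hardness of Approximation}\label{sec:hard}

The reduction passes through set cover instances with small frequencies and small intersections. Set systems are indexed families, so two sets with different indices count as distinct.

\begin{lemma}[Sparse Set Cover]\label{lem:sc}
There is a constant $c_1$ such that, for every sufficiently large integer $\tau$, there are integers $\tau\le D\le\tau^{c_1}$ and $k\le e^\tau\tau^{c_1}$ for which the following problem is NP-hard. The input is an integer $N$ and a set system on a universe $I$. Each set has at most $k$ elements, each element lies in at most $D$ sets, and any two sets share at most $D$ elements. The task is to distinguish two cases.
\begin{itemize}
\item[] \textsc{Yes}: some $N$ sets cover $I$.
\item[] \textsc{No}: every family of at most $\tau N$ sets leaves more than $\tau D^3N$ elements uncovered.
\end{itemize}
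\end{lemma}

We prove this in Section~\ref{sec:sc}. Given such a set system with $n=|I|\ge2$, let $G$ be the graph on $I$ in which two elements are adjacent if some set contains both.

\begin{claim}\label{cl:clique}
A clique $C$ of $G$ that is not contained in any set has at most $D^3$ elements.
\end{claim}
\begin{proof}
Assume $|C|\ge2$. Given a set $S$, choose $i\in C\setminus S$. The at most $D$ sets containing $i$ cover $C$, and each of them meets $S$ in at most $D$ elements. Thus $|C\cap S|\le D^2$ for every $S$. Since $C$ is covered by at most $D$ sets, the claim follows.
\end{proof}

All degrees in $G$ are less than $T=kD$, so we can properly color $G$ with $T$ colors by the greedy method. The elements of a set receive distinct colors. Consequently, \emph{every vertex has at most $D$ neighbors of each color}.

A volume function on $I$ with entries in $[0,1]$ \emph{represents} $G$ if it has the following properties.
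\begin{enumerate}
\item[(R1)] Every clique has volume at most $\bone$.
\item[(R2)] Any two distinct non-adjacent vertices have total volume greater than $1$ in some coordinate.
\item[(R3)] For each color there is a coordinate in which the vertices of that color have volume $1$ and all others have volume $0$.
\end{enumerate}

\begin{lemma}[Representation]\label{lem:rep}
Let $\lambda=\lceil3(D+1)^2\ln(TD)\rceil$. For every fixed integer $s\ge1$, we can compute in polynomial time
\begin{enumerate}
\item a representation of $G$ with at most $2sT^2D^4$ coordinates and precision $W=\lceil n^{1/s}\rceil$;
\item a representation of $G$ with at most $3sT\lambda$ coordinates and a precision $W$ with $\log W=O(n^{1/s})$.
\end{enumerate}
\end{lemma}

We prove this in Section~\ref{sec:rep}. The next lemma passes to capacity $B$.

\begin{lemma}\label{lem:cap}
Let $B\le T$. A representation of $G$ with $d_0$ coordinates can be turned into an instance with capacity $B$, the same precision, and at most $d_0T^{B-1}$ coordinates. In this instance every clique is a configuration, and every configuration is a clique or has at most $B^2$ items.
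\end{lemma}
\begin{proof}
Let $v$ be the representation. Introduce a coordinate $(t,H)$ for every $t\in[d_0]$ and every set $H$ of $B-1$ colors. In this coordinate, item $i$ has volume $1$ if its color is in $H$, and volume $v_t(i)$ otherwise. A clique has at most one item of each color, so by (R1) it is a configuration.

Let $C$ be a configuration. By (R3), it has at most $B$ items of each color. If it has at most $B$ colors, then $|C|\le B^2$. Otherwise, consider two items $i,i'\in C$. Let $H$ consist of $B-1$ colors that occur in $C$ and differ from the colors of $i$ and $i'$. The coordinates $(t,H)$ show that $v_t(i)+v_t(i')\le1$ for all $t$. By (R2), $i$ and $i'$ are adjacent. So $C$ is a clique.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hard} and of Theorem~\ref{thm:tradeoff}, part 2]
Let $\tau\ge B^2$ be sufficiently large, and apply Lemmas~\ref{lem:sc}, \ref{lem:rep} and~\ref{lem:cap} in turn.

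In the \textsc{Yes} case, every set is a configuration, so $\OPT\le N$. Moreover, $n\le kN$. In the \textsc{No} case, Claim~\ref{cl:clique} and $B^2\le D$ imply that each configuration is contained in a set or has at most $D^3$ items. Any $\tau N$ configurations therefore cover only the union of at most $\tau N$ sets and at most $\tau D^3N$ further elements. Hence $\OPT>\tau N$.

There is an absolute constant $c_2$ such that $2TD^2$ and $3T\lambda$ are both at most $\rho=e^\tau\tau^{c_2}$. After padding with zero coordinates, we obtain the gap above in each of two settings:
\begin{enumerate}
\item[(a)] any dimension $d\ge s\rho^{B+1}$, with $W=\lceil n^{1/s}\rceil$;
\item[(b)] any dimension $d\ge s\rho^{B}$, with $\log W=O(n^{1/s})$.
\end{enumerate}
Take $\tau=\lfloor\ln\beta-c_2\ln\ln\beta-1\rfloor$, so that $\rho\le\beta/2$. We choose the setting as follows.
\begin{itemize}
\item If $\Phi(W)=W^a$, use (a) with $s=a+1\le2a$.
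\item If $\Phi(W)=\log^bW$ and $\beta=d^{1/(B+1)}$, use (a) with $s=1$.
\item If $\Phi(W)=\log^bW$ and $\beta=(d/(b+1))^{1/B}$, use (b) with $s=b+1$.
\end{itemize}
In each case the condition on $d$ holds, and $\Phi(W)=o(n)$.

Let $c=c_2+1$. For large $\beta$ we have $\ln\beta-c\ln\ln\beta\le\tau-1$. On a \textsc{Yes} instance, an algorithm with the stated guarantee uses at most $(\tau-1)N+o(n)$ bins. As $n\le kN$, this is at most $(\tau-\frac12)N$ once $n$ exceeds a constant. Smaller instances can be solved exhaustively, so the algorithm distinguishes the two cases. If the guarantee holds only in expectation, Markov's inequality shows that it finds a solution of size at most $\tau N$ with probability at least $1/(2\tau)$. This gives $\mathsf{RP}=\mathsf{NP}$.

Theorem~\ref{thm:hard} is setting (a) with $B=s=1$ and $\beta=\sqrt d$.
\end{proof}

\subsection{Sparse Set Cover}\label{sec:sc}

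We prove Lemma~\ref{lem:sc}. Set
\[
\eta=\tau^{-7},\qquad\Lambda=\tau^{7c_0},\qquad m=\lceil e^\tau\rceil\Lambda^9,\qquad D=\Lambda^2,\qquad k=2m\Lambda .
\]
Start from a \textsc{Label Cover} instance as in Theorem~\ref{thm:lc}. Its degrees and alphabet sizes are at most $\Lambda$. Let $\kappa$ be the degree of the vertices in $Y$, and number the neighbors of each $y\in Y$ from $1$ to $\kappa$.

A \emph{point} is a pair of functions $z:\Gamma\to[\kappa]$ and $\alpha:[\kappa]\times\Sigma\to[m]$. The function $z$ plays the role of Feige's partition system. The function $\alpha$ spreads each set over $m$ copies, which makes intersections small. Given maps $\pi_1,\dots,\pi_\kappa:\Sigma\to\Gamma$ and a set $F\subseteq[\kappa]\times\Sigma\times[m]$, a point \emph{escapes} $F$ if no $(\ell,\sigma,j)\in F$ satisfies both $z(\pi_\ell(\sigma))=\ell$ and $\alpha(\ell,\sigma)=j$.

\begin{lemma}\label{lem:gadget}
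For sufficiently large $\tau$ there is a list $(z_g,\alpha_g)$, $g\in[m^2]$, of points with the following properties.
\begin{enumerate}
\item[(G1)] For all $\ell,\sigma,j$, at most $2m$ indices $g$ have $\alpha_g(\ell,\sigma)=j$.
\item[(G2)] For all $(\ell,\sigma)\ne(\ell',\sigma')$ and all $j,j'$, at most $\Lambda$ indices $g$ have both $\alpha_g(\ell,\sigma)=j$ and $\alpha_g(\ell',\sigma')=j'$.
\item[(G3)] For all $\pi_1,\dots,\pi_\kappa$ and $F$, if a uniformly random point escapes $F$ with probability at least $e^{-\tau-2}$, then at least $\frac12m^2e^{-\tau-2}$ points of the list escape $F$.
\end{enumerate}
\end{lemma}

The proof is in Section~\ref{sec:prob}. The list has constant size, so the reduction finds it by exhaustive search.

\paragraph{Construction.}
The universe is $I=Y\times[m^2]$, and $N=m|X|$. There is a set $S(x,\sigma,j)$ for all $x\in X$, $\sigma\in\Sigma$ and $j\in[m]$. It contains $(y,g)$ if $x$ is a neighbor of $y$, say the $\ell$-th, and
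\[
z_g(\pi_{xy}(\sigma))=\ell\qquad\text{and}\qquad\alpha_g(\ell,\sigma)=j .
\]
By (G1), each set has at most $2m\Lambda=k$ elements. Each element lies in at most $\kappa|\Sigma|\le D$ sets. Two sets that differ only in $j$ are disjoint. By (G2), any other two sets share at most $\Lambda$ elements $(y,g)$ for each of at most $\Lambda$ vertices $y$, and hence at most $D$ elements.

\paragraph{Completeness.}
Given a labeling that satisfies all edges, take the $N$ sets $S(x,\sigma_x,j)$. For an element $(y,g)$, let $\ell=z_g(\gamma_y)$ and let $x$ be the $\ell$-th neighbor of $y$. Then $(y,g)\in S(x,\sigma_x,\alpha_g(\ell,\sigma_x))$.

\paragraph{Soundness.}
Suppose the value is at most $\eta$, and let $\cF$ be a family of at most $\tau N$ sets. Let $f_{x,\sigma}$ be the fraction of indices $j$ with $S(x,\sigma,j)\in\cF$, and let $f_x=\sum_\sigma f_{x,\sigma}$. The average of $f_x$ over $X$ is at most $\tau$. Define
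\[
q_{y,\gamma}=\frac1\kappa\sum_{x\sim y}\Big(1-\prod_{\sigma\in\pi_{xy}^{-1}(\gamma)}(1-f_{x,\sigma})\Big),\qquad
q_y=\sum_\gamma q_{y,\gamma},\qquad M_y=\max_\gamma q_{y,\gamma}.
\]
Since $q_y\le\frac1\kappa\sum_{x\sim y}f_x$ and the graph is biregular, $\E_y[q_y]\le\tau$ for a uniformly random $y\in Y$.

\begin{claim}
$\E_y[M_y]\le2\tau^{-3}$.
\end{claim}
\begin{proof}
Label each $y$ by a label $\gamma_y$ that attains $M_y$. Label each $x$ with $f_x\le\tau^4$ at random, choosing each $\sigma$ with probability at least $f_{x,\sigma}/\tau^4$. Label the other vertices arbitrarily. An edge $xy$ with $f_x\le\tau^4$ is satisfied with probability at least
\[
\tau^{-4}\sum_{\sigma\in\pi_{xy}^{-1}(\gamma_y)}f_{x,\sigma}\ \ge\ \tau^{-4}\Big(1-\prod_{\sigma\in\pi_{xy}^{-1}(\gamma_y)}(1-f_{x,\sigma})\Big).
\]
The last parenthesis is at most $1$, and its average over all edges is $\E_y[M_y]$. By Markov's inequality, at most a $\tau^{-3}$ fraction of the edges have $f_x>\tau^4$. Hence $\tau^{-7}=\eta\ge\tau^{-4}(\E_y[M_y]-\tau^{-3})$.
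\end{proof}

Call $y$ \emph{good} if $q_y\le\tau+1$ and $M_y\le1/(\tau+2)$. By Markov's inequality, for $\tau\ge7$ the fraction of good vertices is at least
\[
\frac1{\tau+1}-\frac{2(\tau+2)}{\tau^3}\ge\frac1{2(\tau+1)} .
\]
Fix a good vertex $y$ with neighbors $x_1,\dots,x_\kappa$. Let $\pi_\ell=\pi_{x_\ell y}$, and let $F$ consist of the triples $(\ell,\sigma,j)$ with $S(x_\ell,\sigma,j)\in\cF$. The element $(y,g)$ is uncovered exactly when $(z_g,\alpha_g)$ escapes $F$.

Consider a uniformly random point. Given $z$, whether it escapes depends on the entries $\alpha(z(\gamma),\sigma)$ with $\gamma\in\Gamma$ and $\sigma\in\pi_{z(\gamma)}^{-1}(\gamma)$. These entries are distinct, and thus independent. The values $z(\gamma)$ are independent as well. Using $1-q\ge\exp(-q/(1-q))$, we find that the escape probability is
\[
\prod_\gamma(1-q_{y,\gamma})\ge\exp\Big(-\frac{q_y}{1-M_y}\Big)\ge e^{-\tau-2}.
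\]
By (G3), and since $|Y|\ge|X|/\Lambda$, the number of uncovered elements is at least
\[
\frac{|X|}{2(\tau+1)\Lambda}\cdot\frac{m^2e^{-\tau-2}}2\ \ge\ \frac{\Lambda^8}{4e^2(\tau+1)}\,N\ >\ \tau\Lambda^6N=\tau D^3N .
\]
This completes the proof of Lemma~\ref{lem:sc}. \qed

\subsection{Representing the Graph}\label{sec:rep}

We prove Lemma~\ref{lem:rep}. Both representations include the $T$ coordinates required by (R3). These satisfy (R1), and they establish (R2) for two vertices of the same color. It remains to separate non-adjacent vertices of different colors.

\paragraph{Polynomial precision.}
Fix two distinct colors $p$ and $p'$. A vertex of color $p$ shares a neighbor of color $p'$ with fewer than $D^2$ other vertices of color $p$. We can therefore split color $p$ greedily into $D^2$ classes, so that no two vertices of a class have a common neighbor of color $p'$. Split color $p'$ in the same way with respect to $p$. The edges between a class $A$ of color $p$ and a class $A'$ of color $p'$ then form a matching.

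For each such pair $(A,A')$, label the vertices of $A\cup A'$ by numbers in $\{0,\dots,n-1\}$, so that two vertices have the same label exactly when they are matched. Write the labels with $s$ digits in base $W=\lceil n^{1/s}\rceil$, and add two coordinates for each digit position. In these coordinates, a vertex with digit $\phi$ has volume
\[
\Big(\frac\phi W,\ 1-\frac\phi W\Big)\ \text{ if it is in }A,\qquad
\Big(1-\frac\phi W,\ \frac\phi W\Big)\ \text{ if it is in }A'.
\]
All other vertices have volume $(0,0)$.

A vertex of $A$ and a vertex of $A'$ fit together in these $2s$ coordinates exactly when all their digits agree, that is, when they are adjacent. This gives (R2). A clique has at most one vertex in $A$ and at most one in $A'$, which gives (R1). The number of coordinates is at most $T+2s\binom T2D^4\le2sT^2D^4$.

\paragraph{Exponential precision.}
We need a cover-free family~\cite{KS64}. A proof of its existence is included in Section~\ref{sec:prob}.

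\begin{lemma}\label{lem:cff}
There are sets $Z_1,\dots,Z_\lambda\subseteq[TD]$ such that, for every $\xi\in[TD]$ and every $R\subseteq[TD]\setminus\{\xi\}$ with $|R|\le D$, some $Z_r$ contains $\xi$ and is disjoint from $R$.
\end{lemma}

This family also has constant size and can be found by exhaustive search. Each vertex shares a neighbor with fewer than $TD$ other vertices of its own color. We can thus give each vertex a \emph{tag} in $[TD]$, so that two vertices of the same color with a common neighbor have different tags.

Fix a color $p$ and an index $r\in[\lambda]$. The \emph{anchors} are the vertices of color $p$ whose tags lie in $Z_r$. The \emph{followers} are the vertices of other colors that are adjacent to at most one anchor. Give the anchors distinct labels from $[n]$. A follower receives the label of its adjacent anchor, or the label $0$ if it has none.

Let $L=\lceil(n+1)^{1/s}\rceil$ and $W=T^L$, so that $\log W=O(n^{1/s})$. Write the labels with $s$ digits in base $L$, and add two coordinates for each digit position. In the first, let $\phi(i)$ be the digit of vertex $i$. In the second, let $\phi(i)$ be $L-1$ minus that digit. In either coordinate, the volume of $i$ is
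\[
1-\frac{T^{\phi(i)+1}-1}W\ \text{ if $i$ is an anchor},\qquad
\frac{T^{\phi(i)}}W\ \text{ if $i$ is a follower},\qquad 0\ \text{ otherwise}.
\]
In total there are at most $T+2sT\lambda\le3sT\lambda$ coordinates.

For (R1), note that a clique has at most $T$ vertices and at most one anchor. If it has no anchor, its volume is at most $T\cdot T^{L-1}/W=1$. If it has an anchor $i$, then all its followers have the label of $i$. Their total volume is at most $(T-1)T^{\phi(i)}/W\le(T^{\phi(i)+1}-1)/W$, so the clique fits.

For (R2), let $i$ and $i'$ be non-adjacent vertices of different colors, and let $i$ have color $p$ and tag $\xi$. The at most $D$ neighbors of $i'$ of color $p$ have distinct tags. Let $R$ be the set of these tags other than $\xi$, and choose $r$ by Lemma~\ref{lem:cff}. For the pair $(p,r)$, the vertex $i$ is an anchor. Every anchor adjacent to $i'$ has tag $\xi$, so there is at most one, and it is not $i$. Hence $i'$ is a follower whose label differs from that of $i$. In some coordinate we therefore have $\phi(i')\ge\phi(i)+1$, and there the two volumes sum to at least $1+1/W$. \qed

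\section{Basic Probabilistic Tools}\label{sec:prob}

We use the Efron--Stein inequality~\cite{ES81,Ste86}. It states that if $F$ is a function of $\rho$ independent random variables, and $F^{(\ell)}$ is its value after the $\ell$-th variable is replaced by an independent copy, then $\mathrm{Var}(F)\le\frac12\sum_{\ell=1}^\rho\E[(F-F^{(\ell)})^2]$.

\begin{proof}[Proof of Lemma~\ref{lem:decay}]
Condition on the first $j-1$ iterations. If $S_{j-1}\ne\emptyset$, then $z_j\ge1$, and each sample contains a given $i\in S_{j-1}$ with probability $1/z_j$. So $i$ survives iteration $j$ with probability $(1-1/z_j)^{\lceil\delta z_j\rceil}\le e^{-\delta}$. This proves the first statement.

Let $F_A=|S_j\cap A|$. Under the same conditioning, $\E[F_A]\le e^{-\delta}|S_{j-1}\cap A|$, and hence
\[
\Delta_j\le\Delta_{j-1}+\sum_{A\in\cA}\big|F_A-\E[F_A]\big| .
\]
The iteration draws $\lceil\delta z_j\rceil\le\OPT$ independent samples. Replacing one of them changes $S_j$ by at most $2K$ items. As the classes are disjoint, $\sum_A(F_A-F_A^{(\ell)})^2\le4K^2$ for every $\ell$. The Efron--Stein inequality gives $\sum_A\mathrm{Var}(F_A)\le2K^2\,\OPT$, and the Cauchy--Schwarz inequality gives
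\[
\sum_A\E\big|F_A-\E[F_A]\big|\le K\sqrt{2|\cA|\cdot\OPT}.
\]
Since $\Delta_0=0$, the second statement follows by induction on $j$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:gadget}]
Choose the $m^2$ points independently and uniformly.

Property (G1) concerns at most $\Lambda^2m$ binomial variables of mean $m$. By the Chernoff bound, each exceeds $2m$ with probability at most $e^{-m/3}$.

Property (G2) concerns at most $\Lambda^4m^2$ binomial variables of mean $1$. Each exceeds $\Lambda$ with probability at most $1/\Lambda!$. Note that $\ln m=\tau+O(\ln\tau)$, whereas $\Lambda\ge\tau^7$.

Property (G3) concerns at most $\Lambda^{\Lambda^2}2^{\Lambda^2m}$ choices of the maps and of $F$. By the Chernoff bound, each choice fails with probability at most $\exp(-m^2e^{-\tau-2}/8)\le\exp(-m\Lambda^9/60)$.

In all three cases the union bound tends to $0$ as $\tau$ grows.
\end{proof}

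\begin{proof}[Proof of Lemma~\ref{lem:cff}]
Put each element into each $Z_r$ independently with probability $1/(D+1)$. A given $Z_r$ works for a given pair $(\xi,R)$ with probability at least $1/(e(D+1))$. There are at most $(TD)^{D+1}$ pairs. The probability that some pair is served by no $Z_r$ is therefore at most $(TD)^{D+1}\exp\big(-\lambda/(e(D+1))\big)<1$.
\end{proof}

\section{Discussion}\label{sec:disc}

We have determined the leading term of the best approximation ratio for $d$VBP as a function of the bin capacity and of the allowed dependence on the precision. For polynomially bounded numbers it is $\frac12\ln d$. In every regime it is attained by iterative randomized rounding, which needs no knowledge of the regime.

Three questions remain. First, our upper and lower bounds differ by an additive $O(\ln\ln\beta)$, and we do not know which of them is closer to the truth. Second, the lower bounds require large $d$. We do not improve the ratio $\frac43+\eps$ of~\cite{KMS23} for $d=2$, and we do not know whether the ratio $1+\ln2+\eps$ for $d=3$ can be achieved with a constant additive term. Third, the running time of our algorithms is $n^{f(d,\eps)}$. In view of the lower bounds for multidimensional \textsc{Knapsack}~\cite{DKM24}, it would be interesting to determine the best ratio attainable in time $f(d)\cdot n^{O(1)}$.

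\end{document}
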